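\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Unramified Galois groups of function fields with prescribed finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve over $\F_q$ and $S$ a set of $u+1$ rational points. Away from the primes dividing $q-1$, the Galois group of the maximal unramified extension of $\F_q(C)$ split at $S$ needs at most $u$ more relations than generators. We prove that, as $C$ and $q$ vary, this is the only constraint that can be seen in finitely many finite quotients. The quotients may have order divisible by the characteristic, and so in characteristic $2$ no finite group is excluded. As a consequence we obtain a function field version of Ozaki's theorem for all finite groups, solvable or not, with the least possible number of split places. We also compute the probability that the $p$-class field tower of a random curve of characteristic $p$ has a given finite Galois group, as $q$ and then the genus tend to infinity.
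\end{abstract}

\maketitle

\section{Introduction}

Which groups occur as the Galois group of the maximal unramified extension of a global field? The basic constraint is due to Shafarevich \cite{Sha}: for a number field without the $\ell$th roots of unity, the number of relations of the $\ell$-class field tower group exceeds the number of generators by at most the rank of the unit group. The basic existence theorem is due to Ozaki \cite{Oza}: every finite $\ell$-group is the $\ell$-class field tower group of some number field. Ozaki's theorem concerns one prime at a time, and it produces fields whose unit rank is far larger than Shafarevich's bound requires. It is natural to ask whether arbitrary finite groups can be realized, and whether the bound on relations is the only constraint when the unit rank is fixed. We answer both questions for function fields without the relevant roots of unity.

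Let $C$ be a smooth projective geometrically connected curve over $\F_q$, and let $S\subset C(\F_q)$ be a set of $u+1$ points, where $u\geq 0$. The ring of functions regular outside $S$ plays the role of a ring of integers of unit rank $u$. We write $\cG(C,S)$ for the Galois group of the maximal unramified extension of $\F_q(C)$ in which every point of $S$ splits completely. For a profinite group $X$, the bound on relations takes the following form, where $h^i=\dim_{\F_\ell}H^i$:
\begin{equation}\label{E:Sha}
h^2(X,V)-h^1(X,V)+h^0(X,V)\leq (u+1)\dim_{\F_\ell} V.
\end{equation}
We say that $X$ \emph{satisfies \eqref{E:Sha}} if this holds for every prime $\ell$ and every finite simple $\F_\ell[X]$-module $V$.

Here is a first consequence of our results.

\begin{theorem}\label{T:Ozaki}
Let $p$ be a prime and let $\Sigma$ be a finite set of primes, none of which divides $p-1$. Let $G$ be a finite $\Sigma$-group and let $u\geq 0$. The following are equivalent.
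\begin{enumerate}
\item There are a power $q$ of $p$ such that $q-1$ has no prime factor in $\Sigma$, a curve $C/\F_q$, and a set $S$ of $u+1$ rational points, such that the maximal pro-$\Sigma$ quotient of $\cG(C,S)$ is isomorphic to $G$.
\item The group $G$ satisfies \eqref{E:Sha}.
\end{enumerate}
\end{theorem}

The set $\Sigma$ may contain $p$, and for $p=2$ it is arbitrary. Every finite group satisfies \eqref{E:Sha} for some $u$, so every finite group occurs in characteristic $2$. For example, $\SL_2(\F_5)=\langle a,b\mid a^3=b^5=(ab)^2\rangle$ occurs with a single split place, for every finite $\Sigma\supset\{2,3,5\}$. Every finite simple group has a profinite presentation with $2$ generators and $18$ relations \cite{GKKL}, and so occurs with $17$ split places. The number of places is an essential part of the statement: if $S$ may be as large as we like, then unwanted extensions can simply be removed one at a time by adding places to $S$.

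\subsection{The main theorems}

For a finitely generated discrete or profinite group $X$, a set of primes $\Sigma$, and a positive integer $N$, let $X^{\Sigma,N}$ be the quotient of $X$ by the intersection of the kernels of all homomorphisms to $\Sigma$-groups of order at most $N$. This is a finite group. When $\Sigma$ is the set of all primes we write $X^{(N)}$.

\begin{theorem}\label{T:realize}
Let $\Lambda$ be a group given by $d\geq 1$ generators and $d+u$ relations. Let $p$ be a prime, $\Sigma$ a set of primes, and $N$ a positive integer. Let $q$ be a sufficiently large power of $p$ such that no prime $\ell\leq N$ in $\Sigma$ divides $q-1$. Then there are a curve $C/\F_q$ of genus $3d$ and a set $S$ of $u+1$ rational points with
\[
\cG(C,S)^{\Sigma,N}\cong \Lambda^{\Sigma,N}.
\]
The proportion of $(u+1)$-pointed curves of genus $3d$ over $\F_q$ with this property is bounded below by a positive constant independent of $q$.
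\end{theorem}

If no prime of $\Sigma$ divides $p-1$, there are infinitely many such $q$, since we can take $q\equiv p \pmod \ell$ for all primes $\ell\leq N$. In particular, for every $\Lambda$ and $N$ there is a pair $(C,S)$ in characteristic $2$ whose unramified $S$-split Galois extensions of degree at most $N$ correspond bijectively, with the same Galois groups, to the normal subgroups of $\Lambda$ of index at most $N$.

Theorem \ref{T:realize} has a converse, and together they give the following characterization.

\begin{theorem}\label{T:closure}
Let $p$ be a prime and let $\Sigma$ be a set of primes, possibly infinite, none of which divides $p-1$. Let $X$ be a finitely generated pro-$\Sigma$ group and let $u\geq 0$. The following are equivalent.
\begin{enumerate}
\item For every $N$ there are a power $q$ of $p$ such that no prime $\ell\leq N$ in $\Sigma$ divides $q-1$, a curve $C/\F_q$, and a set $S$ of $u+1$ rational points, with $\cG(C,S)^{\Sigma,N}\cong X^{\Sigma,N}$.
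\item The group $X$ satisfies \eqref{E:Sha}.
\item For some $d\geq 1$, the group $X$ has a profinite presentation with $d$ generators and $d+u$ relations.
\end{enumerate}
\end{theorem}

For $p=2$ this applies to every finitely generated profinite group. The hypothesis on $q-1$ cannot be removed. We show in Proposition \ref{P:roots} that there are a group $\Lambda$ as in Theorem \ref{T:realize} and an integer $N$ such that $\Lambda^{(N)}$ is not obtained from any curve of odd characteristic.

For $p$-groups in characteristic $p$ we can say how often each group appears. Let $P_{g,q,u}(G)$ be the proportion of isomorphism classes of $(u+1)$-pointed curves $(C,S)$ of genus $g$ over $\F_q$ for which the maximal pro-$p$ quotient of $\cG(C,S)$ is isomorphic to $G$.

\begin{theorem}\label{T:prob}
Let $G$ be a finite $p$-group and let $\delta=h^2(G,\F_p)-h^1(G,\F_p)$. With $q$ running through the powers of $p$, we have
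\[
\lim_{g\to\infty}\limsup_{q\to\infty}P_{g,q,u}(G)=\lim_{g\to\infty}\liminf_{q\to\infty}P_{g,q,u}(G)=\frac{1}{|G|^u|\Aut(G)|}\prod_{j=1}^\infty\bigl(1-p^{\delta-u-j}\bigr).
\]
\end{theorem}

In all of these results the constant field is allowed to grow. We prove nothing about a fixed $\F_q$ or about number fields, and we do not classify the groups that occur when primes of $\Sigma$ divide $q-1$.

\subsection{Relation with prior work}

Hajir, Maire, and Ramakrishna \cite{HMR} gave a simpler and effective proof of Ozaki's theorem. Both proofs proceed by a sequence of $\ell$-extensions of the base field, and give no information at other primes. Bounds of the type \eqref{E:Sha} for profinite Galois groups appear in work of Shusterman \cite{Shu} and Liu \cite{Liu}. We include a short proof of the version we need, but that direction should be regarded as known.

Existence results over function fields have come from the study of distributions. Liu, Wood, and Zureick-Brown \cite{LWZB} computed moments of the unramified Galois groups of $\Gamma$-extensions of $\F_q(t)$, for quotients of order prime to $q(q-1)|\Gamma|$. Sawin and Wood \cite{SW26} allowed primes dividing $q-1$ by keeping track of a fundamental class arising from Artin--Verdier duality, and determined which $\Gamma$-groups then have positive probability. These results concern groups that have order prime to the characteristic and that carry a coprime action of $\Gamma$ with trivial coinvariants. Our theorems need neither condition. Allowing the characteristic to divide the order is what makes a statement about all finite groups possible, because $2$ always divides $q(q-1)$ and a group of odd order is solvable.

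Theorem \ref{T:closure} is an analogue for curves of Sawin and Wood's description \cite{SW24} of the profinite groups that can be approximated by $3$-manifold groups. The probabilities in Theorem \ref{T:prob} are those of the pro-$p$ case of the random group model of Liu and Wood \cite{LW}. The corresponding abelian question was studied by Cais, Ellenberg, and Zureick-Brown \cite{CEZB}, and the $p$-adic monodromy of the Jacobian of the generic curve was found by Ekedahl \cite{Eke}. The inversion of moments in Section \ref{S:prob} is a special case of the method of \cite{SW22}.

Totally degenerate curves were used by Stevenson \cite{Ste} and Sa\"idi \cite{Sai} to produce quotients of geometric fundamental groups in characteristic $p$. Our Lemma \ref{L:Nielsen} is an algebraic counterpart of the connectedness of non-archimedean Schottky space, for which see \cite{PT}.

\subsection{Ideas of the proof}

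When $S$ is a single point, $\cG(C,S)$ is the largest quotient of the geometric fundamental group $\Pi$ on which Frobenius acts trivially. The structure of $\Pi$ is not known in characteristic $p$, and neither is the image of monodromy in its automorphism group. However, degenerating to a rational curve with $g$ nodes exhibits a free quotient of rank $g$. We show that every automorphism of the free group $F$ of rank $g$ is induced by monodromy, by carrying out the Nielsen moves in the boundary of the moduli space. Thus we can prescribe the action of Frobenius on any finite characteristic quotient of $F$. It is easy to write down an automorphism of $F$ whose coinvariants have a given balanced presentation.

What remains is to make sure that the rest of $\Pi$ contributes nothing. It is enough to consider the simple quotients of one open subgroup, and these are of three kinds. Quotients of order $p$ all come from $F$, because the corresponding curve already has the largest possible $p$-rank. Among quotients of order $\ell\neq p$, those coming from $F$ form a Lagrangian subspace of the cohomology. By Poincar\'e duality, any further Frobenius-invariant class would force $q$ to be an eigenvalue on that subspace. Since $q\not\equiv 1\pmod\ell$, we can avoid this eigenvalue without changing the coinvariants. Finally, we cannot describe the non-abelian simple quotients, but a suitable choice of one split point removes all of them at once.

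\subsection{Notation}

Throughout, $p$ is a prime, $q$ is a power of $p$, and $u$ is a non-negative integer.

{\bf Curves:} Unless it is called stable, a curve is smooth, projective, and geometrically connected. For a curve $C/\F_q$ with a rational point $x$, we write $\overline C$ for its base change to $\Fbar$, $\Pi$ for $\pi_1(\overline C,x)$, and $\sigma$ for the arithmetic Frobenius at $x$. Thus $\pi_1(C)=\Pi\rtimes\langle\sigma\rangle$. The group $\cG(C,S)$ is the quotient of $\pi_1(C)$ by the normal subgroup generated by a Frobenius element at each point of $S$. If $C$ has genus $g$, then $\Pi$ is generated by $2g$ elements \cite[X]{SGA1} and $h^1(\Pi,\F_p)\leq g$.

{\bf Groups:} For profinite groups, subgroups are closed, homomorphisms are continuous, and generation is topological. We write $\Sur(X,G)$ for the number of surjections $X\to G$. For an automorphism $\phi$ of $X$, the coinvariant group $X_\phi$ is the quotient of $X$ by the normal subgroup generated by the elements $a^{-1}\phi(a)$. It suffices to let $a$ run through a set of generators.

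\subsection{Outline of the paper}

In Section \ref{S:monodromy} we prove the monodromy statement, and in Section \ref{S:groups} we give two group-theoretic lemmas. These are combined in Section \ref{S:construct} to construct curves. Section \ref{S:NE} contains the non-existence results, and Section \ref{S:main} deduces Theorems \ref{T:Ozaki}, \ref{T:realize}, and \ref{T:closure}. Theorem \ref{T:prob} is proved in Section \ref{S:prob}.

\section{Monodromy of \'etale covers in characteristic $p$}\label{S:monodromy}

In this section we fix $g\geq 2$ and a free group $F$ of rank $g$ with a chosen basis.

For a finite group $Q$, whose order may be divisible by $p$, let $\cH_Q$ be the stack over $\F_p$ classifying a stable pointed curve $(C,x)$ of genus $g$, an \'etale $Q$-torsor over $C$, and a point of the torsor above $x$. The torsor is required to be \'etale also at the nodes. Pointed torsors over a connected scheme have no non-trivial automorphisms. By the base change and finiteness theorems for proper morphisms \cite[XII 5.1, XIV 1.1]{SGA4}, their isomorphism classes form a constructible sheaf on $\Mbar_{g,1}$, whose formation commutes with base change and whose stalk at a geometric point $(C,x)$ is $\Hom(\pi_1(C,x),Q)$. Hence
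\[
\cH_Q\to\Mbar_{g,1}
\]
is representable by algebraic spaces, \'etale, and of finite type. It need not be finite. Since $\Mbar_{g,1}$ is smooth and geometrically irreducible \cite{DM,Knu}, each geometric connected component of $\cH_Q$ is irreducible of dimension $3g-2$ and dominates $\Mbar_{g,1}$.

Let $\gamma=(\gamma_1,\dots,\gamma_g)\in Q^g$. Given a stable curve $D$ of genus $0$ with marked points $x,a_1,b_1,\dots,a_g,b_g$, we glue $a_i$ to $b_i$ for each $i$ to get a stable pointed curve of genus $g$. We get a torsor over it from the trivial left torsor $Q\times D$ by gluing $(h,a_i)$ to $(h\gamma_i,b_i)$, and we mark the point $(1,x)$. This defines a morphism $\Mbar_{0,2g+1}\to\cH_Q$ over $\F_p$. Its source is geometrically connected, so its image lies in a single geometric component $\cH_Q(\gamma)$, and this component is defined over $\F_p$.

If $\gamma$ generates $Q$, then the torsors just constructed are connected. The number of geometric components is locally constant in a proper flat family with geometrically reduced fibers, so every torsor parametrized by $\cH_Q(\gamma)$ is then connected. Pushing out torsors along a homomorphism $e\colon Q\to Q'$ maps $\cH_Q(\gamma)$ to $\cH_{Q'}(e(\gamma))$.

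Two $g$-tuples are \emph{Nielsen equivalent} if they lie in the same orbit of $\Aut(F)$ on $\Hom(F,Q)=Q^g$.

\begin{lemma}\label{L:Nielsen}
If $\gamma$ and $\gamma'$ are Nielsen equivalent, then $\cH_Q(\gamma)=\cH_Q(\gamma')$.
\end{lemma}

\begin{proof}
By Nielsen's theorem, it suffices to treat permuting the entries, inverting an entry, and replacing $\gamma_1$ by $\gamma_1\gamma_2$. The first two are accomplished by permuting the pairs $(a_i,b_i)$ and by exchanging $a_i$ with $b_i$.

For the third, take $D=D_1\cup D_2$ to be two lines meeting at a node $n_0$, with $b_1$ and $a_2$ on $D_2$ and all other marked points on $D_1$. After gluing, $D_1$ and $D_2$ meet in three nodes, namely $n_0$, $n_1=(a_1\sim b_1)$, and $n_2=(a_2\sim b_2)$. In the torsor attached to $\gamma$, passing from $D_1$ to $D_2$ through $n_0,n_1,n_2$ is right multiplication by
\[
1,\quad \gamma_1,\quad \gamma_2^{-1},
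\]
respectively. If we change the trivialization over $D_2$ by right multiplication by $\gamma_2$, these become $\gamma_2$, $\gamma_1\gamma_2$, and $1$. Now regard $n_2$ as the node of the genus $0$ curve, and regard the two branches at $n_0$ as the second pair of marked points, with $a_2$ on $D_1$ and $b_2$ on $D_2$. This exhibits the same pointed torsor as one attached to $(\gamma_1\gamma_2,\gamma_2,\dots,\gamma_g)$. The two components therefore have a point in common.
\end{proof}

\begin{proposition}\label{P:monodromy}
Let $R$ be a characteristic subgroup of finite index in $F$, and let $Q=F/R$. There is a constant $c>0$ such that, for all sufficiently large $q$ and every $\phi\in\Aut(F)$, at least $cq^{3g-2}$ isomorphism classes of pointed curves $(C,x)$ of genus $g$ over $\F_q$ admit a surjection $f\colon\Pi\to Q$ with
\[
f(\sigma a\sigma^{-1})=\phi(f(a))\quad\text{for all }a\in\Pi.
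\]
\end{proposition}

\begin{proof}
Let $\gamma$ be the image in $Q^g$ of the basis of $F$, and let $A$ be the image of $\Aut(F)$ in $\Aut(Q)$. For $\phi\in A$, the tuple $\phi(\gamma)$ is the image of another basis of $F$, and so is Nielsen equivalent to $\gamma$. By Lemma \ref{L:Nielsen}, the action of $A$ by pushout preserves $\cH_Q(\gamma)$.

A general pointed curve has no non-trivial automorphisms, so some dense open $U\subset \cM_{g,1}$ is a scheme. Choose a non-empty affine open $W\subset\cH_Q(\gamma)$, defined over $\F_p$ and lying over $U$, and replace it by the intersection of its translates under $A$. Then $W$ is a geometrically irreducible quasi-projective variety with an action of $A$.

For $\psi\in A$, the points $w\in W(\Fbar)$ with $\operatorname{Frob}_q(w)=\psi(w)$ are the $\F_q$-points of a twist of $W$. By the Lang--Weil estimate there are $(1+o(1))q^{3g-2}$ of them. Each one lies over a point of $U(\F_q)$, and so consists of a pointed curve over $\F_q$ and a surjection $f\colon\Pi\to Q$. On the fiber $\Hom(\Pi,Q)$, Frobenius acts through the conjugation action of $\sigma$ on $\Pi$, and $A$ acts by composition. Taking $\psi=\phi^{-1}$ gives the required identity. The fibers of $W\to U$ have at most $|Q|^{2g}$ elements and $A$ is finite, so the count follows, uniformly in $\phi$.
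\end{proof}

\section{Group theory preliminaries}\label{S:groups}

The first lemma is due to Lubotzky \cite{Lub}. We recall the argument.

\begin{lemma}\label{L:presentation}
A finitely generated profinite group $X$ that satisfies \eqref{E:Sha} has a profinite presentation with $d$ generators and $d+u$ relations, for some $d\geq 1$.
\end{lemma}

\begin{proof}
Write $X=P/R$ with $P$ free profinite of rank $d\geq 1$. For a simple $X$-module $V$ we have $H^2(P,V)=0$ and $h^1(P,V)-h^0(P,V)=(d-1)\dim V$. The five-term exact sequence gives
\[
\dim\Hom_P(R,V)=h^2(X,V)-h^1(X,V)+h^0(X,V)+(d-1)\dim V\leq (d+u)\dim V.
\]
Let $R_0$ be the intersection of the subgroups that are maximal among the proper open subgroups of $R$ normal in $P$. A subset normally generates $R$ if and only if it normally generates $R/R_0$. This quotient is a product of non-abelian minimal normal subgroups of $P/R_0$ and of powers $V^{m_V}$ of pairwise non-isomorphic simple $X$-modules.

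With $\kappa=\End_X(V)$, the inequality above says that $m_V\leq (d+u)\dim_\kappa V$, so the module $V^{m_V}$ is generated by $d+u$ elements. Choose $d+u$ elements of $R/R_0$ that generate each $V^{m_V}$, the first of which is non-trivial in every non-abelian factor. These normally generate $R/R_0$.
\end{proof}

The second lemma produces the automorphism that will serve as Frobenius.

\begin{lemma}\label{L:automorphism}
Let $\Lambda_0=\langle x_1,\dots,x_d\mid r_1,\dots,r_d\rangle$, and let $\Lambda_0\to G$ be a surjection onto a finite group. Let $F$ be free on $x_i,y_i,z_i$ for $1\leq i\leq d$. Map $F$ onto $\Lambda_0$ by sending the $y_i$ and $z_i$ to $1$, and let $K=\ker(F\to G)$. Let $m$ and $\lambda$ be positive integers with $\lambda(\lambda-1)$ prime to $m$. Then there is a $\phi\in\Aut(F)$ such that
\begin{enumerate}
\item the map $F\to\Lambda_0$ induces an isomorphism $F_\phi\cong\Lambda_0$, and
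\item for every prime $\ell\mid m$, the operator $\phi^*-\lambda$ is invertible on $\Hom(K,\F_\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_d$, to be chosen below, be products of conjugates of the $y_j^{\pm1}$ by words in the $x_j$. Put $w_i=r_it_i$, which is a word in the $x_j$ and $y_j$. Define
\[
\phi(x_i)=y_ix_i,\qquad \phi(y_i)=z_iy_i,\qquad \phi(z_i)=z_i\,\phi(w_i),
\]
where $\phi(w_i)$ is determined by the first two formulas. If we replace first the $x_i$, then the $y_i$, and then the $z_i$ by their images, each step takes a basis of $F$ to a basis. So $\phi$ is an automorphism. The group $F_\phi$ is obtained by killing the $y_i$, the $z_i$, and the $\phi(w_i)$. Modulo the $y_j$ and $z_j$ we have $\phi(w_i)=r_i$, which proves (1). In particular, $\phi$ preserves $K$ and acts trivially on $G$.

Let $V=\F_\ell[G]$. Restricting a cocycle to $K$ and taking the coefficient of the identity gives a map $Z^1(F,V)\to\Hom(K,\F_\ell)$. It commutes with $\phi^*$, and it is surjective by Shapiro's lemma. So for (2) it suffices to arrange that every cocycle $c$ with $c\circ\phi=\lambda c$ is zero.

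Let $\mathbf x,\mathbf y,\mathbf z\in V^d$ be the vectors of values of $c$ on the $x_i$, $y_i$, and $z_i$. Since the $y_i$, $z_i$, and $r_i$ act trivially on $V$, the vector of values of $c$ on the $w_i$ is $J\mathbf x+T\mathbf y$. Here $J$ is the matrix of Fox derivatives of the $r_i$, with entries in $\Z[G]$, and each factor $ay_j^{\pm1}a^{-1}$ of $t_i$ contributes $\pm a$ to the entry $T_{ij}$. By choosing the $t_i$ we can make $T$ any $d\times d$ matrix over $\Z[G]$. The equation $c\circ\phi=\lambda c$ gives
\[
\mathbf y=(\lambda-1)\mathbf x,\qquad \mathbf z=(\lambda-1)\mathbf y,\qquad \lambda(J\mathbf x+T\mathbf y)=(\lambda-1)\mathbf z,
\]
and hence
\[
\bigl((\lambda-1)^3I-\lambda J-\lambda(\lambda-1)T\bigr)\mathbf x=0.
\]
As $\lambda(\lambda-1)$ is invertible modulo $m$, we can choose $T$ so that the matrix on the left is congruent to the identity modulo $m$. Then $\mathbf x=\mathbf y=\mathbf z=0$ for every $\ell\mid m$.
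\end{proof}

\section{Construction of the curves}\label{S:construct}

The goal of this section is the following proposition, from which all of our existence results follow. Given a squarefree positive integer $M$, we write $\Phi(H)=[H,H]H^M$ for a discrete or profinite group $H$. Thus $\Phi(H)$ is the intersection of the kernels of the homomorphisms $H\to\F_\ell$ with $\ell\mid M$.

\begin{proposition}\label{P:construct}
Let $\Lambda=\langle x_1,\dots,x_d\mid r_1,\dots,r_{d+u}\rangle$ with $d\geq 1$, and let $\Lambda\to G$ be a surjection onto a finite group, with kernel $\Lambda'$. Let $M$ and $N$ be positive integers, with $M$ squarefree. If $q$ is sufficiently large and $q-1$ is prime to $M$, then there are a curve $C/\F_q$ of genus $3d$, a set $S$ of $u+1$ rational points, and a surjection from $Y=\cG(C,S)$ to $G$, with kernel $Y'$, such that
\begin{enumerate}
\item there is an isomorphism $Y/\Phi(Y')\cong\Lambda/\Phi(\Lambda')$ compatible with the maps to $G$, and
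\item $Y'$ has no non-abelian simple quotient of order at most $N$.
\end{enumerate}
The proportion of $(u+1)$-pointed curves of genus $3d$ over $\F_q$ admitting such a surjection is bounded below by a positive constant independent of $q$.
\end{proposition}

\begin{proof}
{\bf I. Choice of the curve.}
Let $g=3d$, and let $\Lambda_0$ be the group defined by the first $d$ relations. Let $F$, $K$, and $\phi$ be given by Lemma \ref{L:automorphism}, with $\lambda=q$ and with $m$ the prime-to-$p$ part of $M$. Note that $F$ and $K$ do not depend on $q$. Let $R$ be the intersection of all subgroups of $F$ of index at most $|G|M^3$. It is characteristic of finite index, and it is contained in $\Phi(K)$. Let $(C,x)$ and $f\colon\Pi\to F/R$ be given by Proposition \ref{P:monodromy}.

Let $\Pi'=f^{-1}(K/R)$. This is the fundamental group of a connected \'etale $G$-cover $\overline C{}'$ of $\overline C$. By the formulas of Riemann--Hurwitz and Schreier, the genus of $\overline C{}'$ and the rank of $K$ are both equal to
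\[
g'=1+|G|(g-1).
\]
Since $\phi$ acts trivially on $G$, the map $\Pi\to G$ extends to a homomorphism $\pi_1(C)\to G$ with kernel $\Pi'\rtimes\langle\sigma\rangle$.

{\bf II. Abelian quotients.}
For a prime $\ell\mid M$, pullback along $f$ identifies $\Hom(K,\F_\ell)$ with a subspace $L$ of $\Hom(\Pi',\F_\ell)=H^1(\overline C{}',\F_\ell)$ of dimension $g'$. Write $\sigma^*$ for pullback along conjugation by $\sigma$. It preserves $L$ and acts on it as $\phi^*$. We claim that every $\sigma^*$-invariant element of $H^1(\overline C{}',\F_\ell)$ lies in $L$.

If $\ell=p$, then $h^1(\overline C{}',\F_p)\leq g'$, so $L$ is the whole space.

Suppose that $\ell\neq p$, and let $a,b\in L$. Since $K$ is free, the homomorphism $(a,b)\colon K\to\F_\ell^2$ lifts to the group of upper unitriangular $3\times3$ matrices over $\F_\ell$. The kernel of the lift has index at most $|G|\ell^3$ in $F$, and so contains $R$. Hence $(a,b)\colon\Pi'\to\F_\ell^2$ also lifts, which means that $a\cup b=0$. Thus $L$ is isotropic for the cup product. By Poincar\'e duality, this is a perfect pairing on a space of dimension $2g'$, and so $L=L^\perp$.

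We have $\sigma^*a\cup\sigma^*b=q(a\cup b)$ for all $a,b\in H^1(\overline C{}',\F_\ell)$. If $\sigma^*a=a$, it follows that $a\cup(\sigma^*-q)b=0$ for all $b\in L$. By Lemma \ref{L:automorphism}(2) we have $(\sigma^*-q)L=L$. Therefore $a\in L^\perp=L$, and the claim is proved.

The kernel of the surjection $\Pi/\Phi(\Pi')\to F/\Phi(K)$ lies in the finite abelian group $\Pi'/\Phi(\Pi')$. By the claim, it is killed by every $\sigma$-invariant character of that group, and so it lies in the image of $\sigma-1$. Passing to coinvariants, we obtain
\begin{equation}\label{E:coinv}
\bigl(\Pi/\Phi(\Pi')\bigr)_\sigma\cong\bigl(F/\Phi(K)\bigr)_\phi\cong\Lambda_0/\Phi(\Lambda_0'),
\end{equation}
where $\Lambda_0'=\ker(\Lambda_0\to G)$.

{\bf III. Choice of the points.}
Let $\Psi$ be the intersection of the kernels of all surjections from $\Pi'$ to non-abelian simple groups of order at most $N$. Then $\Pi'/\Psi=T_1\times\dots\times T_s$ is a product of such groups, and conjugation by $\sigma$ permutes the factors.

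If $\sigma$ normalizes $T_i$, then there is at most one $\omega_i\in T_i$ for which $\omega_i\sigma$ centralizes $T_i$, because $T_i$ has trivial center. Hence there is an $\omega\in\Pi'$ such that $\omega\sigma$ centralizes none of the $T_i$. Since $\Pi'/\Psi$ is perfect, we may take $\omega\in\Phi(\Pi')$. Put $k_0=\omega$. For $1\leq j\leq u$, choose $k_j\in\Pi'$ such that $f(k_j)$ is the image of $r_{d+j}\in K$.

Let $\Pi''=\Psi\cap\Phi(\Pi')$, which is normal in $\pi_1(C)$. Since $\Pi'$ is generated by $2g'$ elements, the index $n=[\Pi:\Pi'']$ is bounded independently of $q$ and $C$. The subgroup generated by $\Pi''$ and $k_j\sigma$ corresponds to a geometrically connected \'etale cover of $C$ of degree $n$. This cover has bounded genus, so by the Weil bound it has $q+O(\sqrt q)$ rational points. Their images are at least $q/n+O(\sqrt q)$ rational points of $C$, each with a Frobenius element in $\Pi''k_j\sigma$. For $q$ large we can therefore choose a set $S$ of $u+1$ distinct rational points, with Frobenius elements
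\[
\sigma_j\in\Pi''k_j\sigma\qquad(0\leq j\leq u).
\]
The original point $x$ need not belong to $S$.

{\bf IV. Verification.}
The $\sigma_j$ lie in $\Pi'\rtimes\langle\sigma\rangle$, so $\pi_1(C)\to G$ factors through $Y$. Its kernel $Y'$ is the image of $\Pi'\rtimes\langle\sigma\rangle$. This is also the image of $\Pi'$, because $\sigma_0\in\Pi'\sigma$ is trivial in $Y$.

Modulo $\Phi(\Pi')$ we have $\sigma_0\equiv\sigma$ and $\sigma_j\equiv k_j\sigma$. Thus $Y/\Phi(Y')$ is the quotient of $(\Pi/\Phi(\Pi'))_\sigma$ by the normal subgroup generated by $k_1,\dots,k_u$. Under \eqref{E:coinv} these elements become $r_{d+1},\dots,r_{d+u}$, and (1) follows.

Suppose that $Y'$ has a non-abelian simple quotient of order at most $N$. The resulting surjection from $\Pi'$ is, up to isomorphism, the projection to some $T_i$. Since $\sigma_0$ is trivial in $Y$, this projection is invariant under conjugation by $\sigma_0$, and so $\sigma_0$ centralizes $T_i$. But $\sigma_0$ acts on $\Pi'/\Psi$ as $\omega\sigma$ does. This contradiction proves (2).

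Finally, Proposition \ref{P:monodromy} gives $\gg q^{3g-2}$ pointed curves $(C,x)$, and hence $\gg q^{3g-3}$ curves $C$. Each has $\gg q^{u+1}$ choices of $S$ and a bounded number of automorphisms. The total number of $(u+1)$-pointed curves of genus $g$ is $O(q^{3g-2+u})$, which gives the last assertion.
\end{proof}

\section{Non-existence results}\label{S:NE}

Let $Y=\cG(C,S)$, where $S$ consists of $u+1$ rational points, and let $V$ be a finite $\F_\ell[Y]$-module. We allow $\ell=p$. Let $Z$ be the kernel of $\pi_1(C)\to Y$. Since $H^1(\pi_1(C),V)=H^1(C,V)$ and $H^2(\pi_1(C),V)$ injects into $H^2(C,V)$, we have an exact sequence
\begin{equation}\label{E:five}
0\to H^1(Y,V)\to H^1(C,V)\to\Hom_{\pi_1(C)}(Z,V)\to H^2(Y,V)\to H^2(C,V).
\end{equation}
The group $Z$ is normally generated by $u+1$ elements, so the third term has dimension at most $(u+1)\dim V$. The exact sequences
\[
0\to H^{i-1}(\overline C,V)_\sigma\to H^i(C,V)\to H^i(\overline C,V)^\sigma\to0
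\]
of finite groups show that $H^3(C,V)=H^2(\overline C,V)_\sigma$ and that
\begin{equation}\label{E:Euler}
h^0(C,V)-h^1(C,V)+h^2(C,V)-h^3(C,V)=0.
\end{equation}

\begin{proposition}\label{P:Sha}
If $\ell\nmid q-1$, then the inequality \eqref{E:Sha} holds for $Y$ and $V$.
\end{proposition}

\begin{proof}
By \eqref{E:five} and \eqref{E:Euler}, it suffices to show that $H^3(C,V)=0$. If $\ell=p$, then $H^2(\overline C,V)=0$. If $\ell\neq p$, then $H^2(\overline C,V)=V_\Pi(-1)$, where $V_\Pi$ is the module of coinvariants. Because $S$ contains a rational point, $\Pi$ surjects onto $Y$, and so $\sigma$ acts trivially on $V_\Pi$. It therefore acts on $V_\Pi(-1)$ by the scalar $q^{-1}\neq1$, and the coinvariants vanish.
\end{proof}

When $\ell\mid q-1$, duality gives a constraint of a different kind. The inequality in the next proof is a weak function field form of one proved by Sawin and Wood \cite{SW26} for number fields.

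\begin{proposition}\label{P:roots}
Let $\ell$ be a prime and let $u\geq0$. There are a group $\Lambda$, given by $d$ generators and $d+u$ relations for some $d$, and an integer $N$, such that $\cG(C,S)^{(N)}\not\cong\Lambda^{(N)}$ whenever $q\equiv1\pmod\ell$ and $|S|=u+1$.
\end{proposition}

\begin{proof}
Let $n=\ell^3-1$, let $\zeta$ generate $\F_{\ell^3}^\times$, and let $P(T)=\sum_jc_jT^j\in\Z[T]$ lift its minimal polynomial over $\F_\ell$. Since $\ell^i+1<n$ for $i=0,1,2$, we have $P(\zeta^{-1})\neq0$. Put
\[
\Lambda=\Bigl\langle t,a_1,\dots,a_{u+2}\Bigm| t^n,\ \prod_j(t^ja_it^{-j})^{c_j}\ \ (1\leq i\leq u+2)\Bigr\rangle,
\]
and add $u$ trivial relations. Let $V=\F_{\ell^3}$, with $t$ acting by $\zeta$ and the $a_i$ acting trivially.

A class in $H^1(\Lambda,V)$ has a unique representative vanishing on $t$, and its values on the $a_i$ are subject only to being killed by $P(t)$. The same holds for the dual module $V^\vee$. Hence $h^1(\Lambda,V)=3(u+2)$ and $h^1(\Lambda,V^\vee)=0$. Cocycles correspond to homomorphisms to semidirect products of order $N=n\ell^3$, so the same equalities hold for any $Y=\cG(C,S)$ with $Y^{(N)}\cong\Lambda^{(N)}$.

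If $q\equiv1\pmod\ell$, then $\mu_\ell\cong\F_\ell$, so $H^i(C,V)$ is dual to $H^{3-i}(C,V^\vee)$. Neither $V$ nor $V^\vee$ has invariants, so \eqref{E:Euler} gives $h^1(C,V)=h^2(C,V)=h^1(C,V^\vee)$. By \eqref{E:five},
\[
h^1(Y,V)\leq h^1(C,V^\vee)\leq h^1(Y,V^\vee)+3(u+1),
\]
which is a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{S:main}

\begin{proof}[Proof of Theorem \ref{T:realize}]
Apply Proposition \ref{P:construct} with $G=\Lambda^{\Sigma,N}$ and with $M$ the product of the primes $\ell\leq N$ in $\Sigma$. Since $G$ embeds in a product of $\Sigma$-groups of order at most $N$, the surjection $Y\to G$ factors through $Y^{\Sigma,N}$.

If $Y^{\Sigma,N}\to G$ is not injective, then there is a surjection from $Y$ to a $\Sigma$-group $B$ of order at most $N$ in which the image $B'$ of $Y'$ is non-trivial. After replacing $B$ by a quotient, we may assume that $B'$ is a minimal normal subgroup of $B$, and hence a power of a simple group. By Proposition \ref{P:construct}(2), $B'$ is an elementary abelian $\ell$-group, and necessarily $\ell\mid M$. So $Y\to B$ factors through $Y/\Phi(Y')$. By Proposition \ref{P:construct}(1), we obtain a homomorphism $\Lambda\to B$ that is non-trivial on $\Lambda'$. This contradicts the definition of $G$.
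\end{proof}

\begin{proof}[Proof of Theorem \ref{T:closure}]
Assume (1), and let $V$ be a simple $\F_\ell[X]$-module. If $\ell\notin\Sigma$, then $H^1(X,V)=H^2(X,V)=0$ and \eqref{E:Sha} holds, so suppose that $\ell\in\Sigma$. Let $W$ be a finite-dimensional subspace of $H^2(X,V)$. Choose a finite quotient $B$ of $X$ through which the action on $V$ factors and such that $W$ lies in the image of $H^2(B,V)$. Let $Y=\cG(C,S)$ be given by (1) for $N=|B||V|$, so that $B$ is also a quotient of $Y$.

One-cocycles of $X$ with values in $V$ correspond to lifts of $X\to B$ to $V\rtimes B$. A class in $H^2(B,V)$ vanishes on $X$ if and only if $X\to B$ lifts to the corresponding extension of $B$ by $V$. All of these lifts factor through $X^{\Sigma,N}$, and the same statements hold for $Y$. Hence $h^i(X,V)=h^i(Y,V)$ for $i=0,1$, and $\dim W\leq h^2(Y,V)$. As $\ell\leq N$, we have $\ell\nmid q-1$, and Proposition \ref{P:Sha} gives
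\[
\dim W-h^1(X,V)+h^0(X,V)\leq(u+1)\dim V.
\]
Since $W$ was arbitrary, (2) follows.

That (2) implies (3) is Lemma \ref{L:presentation}.

Assume (3), and let $P$ be the free profinite group on the $d$ generators. Given $N$, replace each relator by an element of the discrete free group that has the same image in $P^{(N)}$. The resulting discrete group $\Lambda$ satisfies $\Lambda^{\Sigma,N}\cong X^{\Sigma,N}$, and (1) follows from Theorem \ref{T:realize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Ozaki}]
If (1) holds, then $G$ satisfies condition (1) of Theorem \ref{T:closure}, with the same curve for every $N$. This gives (2).

Assume (2). By Lemma \ref{L:presentation}, we have $G=P/R$, where $P$ is free profinite of rank $d\geq 1$ and $R$ is normally generated by $d+u$ elements. Let $M$ be the product of the primes in $\Sigma$. The subgroup $\Phi(R)$ is open in $P$, so we may replace each relator by an element of the discrete free group in the same coset of $\Phi(R)$. This gives a discrete group $\Lambda$ and a surjection $\Lambda\to G$ whose kernel satisfies $\Phi(\Lambda')=\Lambda'$.

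By the classification of finite simple groups, there are only finitely many simple $\Sigma$-groups. Let $N$ bound their orders, and apply Proposition \ref{P:construct} with a large power $q$ of $p$ satisfying $q\equiv p\pmod M$. Then $Y'$ has no simple $\Sigma$-group as a quotient, abelian or not, and hence no non-trivial pro-$\Sigma$ quotient. So the maximal pro-$\Sigma$ quotient of $Y$ is $Y/Y'=G$.
\end{proof}

\section{Probabilities from moments}\label{S:prob}

In this section we prove Theorem \ref{T:prob}. We begin with the moments.

\begin{lemma}\label{L:moments}
Let $E$ be a finite $p$-group, and suppose that $g\geq2$ and $g>h^1(E,\F_p)$. As $q\to\infty$, the average of $\Sur(\cG(C,S),E)$ over the $(u+1)$-pointed curves of genus $g$ over $\F_q$ tends to $|E|^{-u}$.
\end{lemma}

\begin{proof}
Let $\cH\subset\cH_E$ be the open and closed locus of connected torsors. We first show that $\cH$ is geometrically irreducible.

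Let $F$ be free of rank $g$, let $Q=F^{(|E|)}$, and let $\gamma\in Q^g$ be the image of the basis. Since $\cH_Q(\gamma)$ dominates $\Mbar_{g,1}$, it has a point above the geometric generic pointed curve, which is a surjection $f\colon\Pi\to Q$. Composing $f$ with the surjections $e\colon Q\to E$ gives $\Sur(F,E)$ distinct surjections $\Pi\to E$. There are no others, because the maximal pro-$p$ quotient of $\Pi$ is generated by $g$ elements. Every component of $\cH$ dominates $\Mbar_{g,1}$, so every component has the form $\cH_E(e(\gamma))$. By a theorem of Dunwoody \cite{Dun}, all generating $g$-tuples of a finite solvable group that can be generated by fewer than $g$ elements are Nielsen equivalent. By Lemma \ref{L:Nielsen}, there is only one component.

The function $\Sur(\cG(C,S),E)$ is bounded by $|E|^g$. We may therefore restrict the average to pointed curves lying over a dense open subscheme $U\subset\cM_{g,1}$ over which $\cH$ is finite \'etale. An $\F_q$-point of $\cH$ above $(C,x)\in U(\F_q)$ is a $\sigma$-invariant surjection $\Pi\to E$, that is, a surjection $\cG(C,\{x\})\to E$.

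Let $W$ be the $u$-fold fiber power, over $\cH|_U$, of the total space of the universal torsor, with the locus removed where two of the resulting $u+1$ points of $C$ coincide. It is geometrically irreducible of dimension $3g-2+u$. A rational point of $C$ has $|E|$ rational preimages in the torsor if it splits, and none otherwise. So $W$ has exactly $|E|^u\Sur(\cG(C,S),E)$ rational points above $(C,S)$. The lemma follows by applying the Lang--Weil estimate to $W$ and to $\cM_{g,u+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:prob}]
Let $X$ be the maximal pro-$p$ quotient of $\cG(C,S)$. For a surjection $f\colon X\to G$, let $e(f)$ be the dimension of the space of $X$-invariant homomorphisms $\ker f\to\F_p$. This is finite, and since $X$ is a pro-$p$ group it vanishes exactly when $f$ is an isomorphism. Write $\binom{e}{k}_p$ for the number of $k$-dimensional subspaces of $\F_p^e$, and put
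\[
B_k(X)=\sum_f\binom{e(f)}{k}_p.
\]

Then $|\GL_k(\F_p)|\,B_k(X)$ counts pairs consisting of $f$ and an $X$-invariant surjection $\ker f\to\F_p^k$. For each $\alpha\in H^2(G,\F_p^k)$, fix a central extension $E_\alpha$ representing $\alpha$. Such a pair amounts to a class $\alpha$ together with a surjection $X\to E_\alpha$, taken up to automorphisms of the extension. These automorphisms form the group $\Hom(G,\F_p^k)$, which acts freely on the surjections. Hence
\[
B_k(X)=\frac{1}{|\GL_k(\F_p)|\,p^{kh^1(G,\F_p)}}\sum_{\alpha}\Sur(X,E_\alpha).
\]
There are $p^{kh^2(G,\F_p)}$ classes $\alpha$, and each $E_\alpha$ has order $p^k|G|$. By Lemma \ref{L:moments}, for $g$ large in terms of $k$ and $G$, the average of $B_k(X)$ tends as $q\to\infty$ to
\[
b_k=\frac{p^{k(\delta-u)}}{|G|^u\,|\GL_k(\F_p)|}.
\]

For $e\geq1$, induction on $m$ gives
\[
\sum_{k=0}^m(-1)^kp^{\binom k2}\binom ek_p=(-1)^mp^{\binom{m+1}2}\binom{e-1}m_p,
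\]
while for $e=0$ the left side equals $1$. It follows that $\sum_{k\leq m}(-1)^kp^{\binom k2}B_k(X)$ is an upper bound for the number of isomorphisms $X\to G$ when $m$ is even, and a lower bound when $m$ is odd. The average number of isomorphisms is $|\Aut(G)|\,P_{g,q,u}(G)$. We now let $q$, then $g$, and then $m$ tend to infinity. By the $q$-binomial theorem, both bounds tend to
\[
\sum_{k=0}^\infty(-1)^kp^{\binom k2}b_k=\frac1{|G|^u}\prod_{j=1}^\infty\bigl(1-p^{\delta-u-j}\bigr).\qedhere
\]
\end{proof}

\end{document}
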